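\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true,linkcolor=black,urlcolor=cyan,citecolor=magenta]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newtheorem{thm}{Theorem}

\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
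\newcommand{\cW}{\mathcal W}
\newcommand{\e}{\mathsf e}

\title[The Feyzbakhsh-Thomas programme for uniruled $3$-folds]{On the Feyzbakhsh-Thomas programme for uniruled $3$-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective $3$-fold with an ample class $H$ such that $K_X\cdot H^2<0$, for example any Fano or toric $3$-fold with any polarization. We express the descendant Donaldson-Thomas invariants of Gieseker semistable sheaves of every positive rank on $X$ through those of rank $1$, and also through those of stable sheaves of pure dimension $2$. This extends a theorem of Karpov on Fano $3$-folds with even canonical class.

In general the stacks needed for the wall-crossing on $X$ are not quasi-smooth. We construct a birational model of $X$ on which they are.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
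\tableofcontents

\section{Introduction}

\subsection{} On a Calabi-Yau $3$-fold, the Donaldson-Thomas invariants of any rank can be recovered from those of rank $0$, and from those of rank $1$. Feyzbakhsh and Thomas \cite{FT,FT1} proved this assuming the generalized Bogomolov-Gieseker inequality of \cite{BMT}. That assumption has since been removed by Li, Liu, Perry and Zhao \cite{LLPZ} and by Rekuski \cite{Re}.

Joyce asked for an analogue for Fano $3$-folds \cite[Problem 7.71(e)]{Joy}, where the virtual dimension is positive. Karpov \cite[Theorem 1]{Ka} obtained the reduction to rank $0$ for Fano $3$-folds which have even canonical class, satisfy the inequality of \cite{BMT}, and are polarized by a class proportional to $K_X$. We prove both reductions under the single hypothesis $K_X\cdot H^2<0$, which is the numerical condition used to define the invariants.

\subsection{} Let $X$ be a smooth complex projective $3$-fold, and let $H$ be ample with $K_X\cdot H^2<0$. A semistable torsion-free sheaf $E$ has $\Ext^3(E,E)=\Hom(E,E\otimes K_X)^*=0$. So the moduli stack $\mathcal M(v)$ of Gieseker semistable sheaves in a class $v$ of positive rank carries Joyce's virtual class \cite{Joy}. Its \emph{descendant integrals} are the numbers
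\begin{equation}\label{integral}
\int_{[\mathcal M(v)]^{vir}}P\bigl(\ch_{k_1}(\gamma_1),\ldots,\ch_{k_l}(\gamma_l)\bigr),\qquad
\ch_k(\gamma)=\pi_{1*}\bigl(\ch_k(\mathcal U)\cup\pi_2^*\gamma\bigr),
\end{equation}
where $\mathcal U$ is the universal sheaf, $\gamma_i\in H^*(X,\mathbb Q)$, and $P$ is a polynomial of weight $0$.

\begin{thm}\label{main}
\textit{Let $X$ be a smooth projective $3$-fold, $H$ an ample class with $K_X\cdot H^2<0$, and $v$ a class of positive rank. Every integral \eqref{integral} is a universal expression in}
\begin{enumerate}
\item[a)] \textit{descendant integrals over Hilbert schemes of subschemes of $X$ of dimension at most $1$; and also in}
\item[b)] \textit{descendant integrals over moduli spaces of Gieseker stable sheaves of pure dimension $2$ on $X$, in classes with no strictly semistable sheaves and with $\Ext^3(E,E)=0$ throughout.}
\end{enumerate}
\end{thm}

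The hypothesis holds for every polarization if $-K_X$ is effective and non-zero, and so for all Fano and all toric $3$-folds. Every uniruled $3$-fold has a smooth model to which the theorem applies. Thus it covers singular Fano $3$-folds, del Pezzo fibrations and conic bundles, after resolution, whether or not they are birational to a smooth Fano $3$-fold.

\subsection{} Here a \emph{universal expression} is a polynomial with rational coefficients obtained by finitely many substitutions from the identities \eqref{lie}, \eqref{treesum}, \eqref{blowup} and \eqref{inverse} below. Their coefficients are computed from cohomology rings, Chern classes, polarizations, and auxiliary constants which only have to be large. As in \cite{FT1}, the sums run over countably many classes, and finitely many terms are non-zero.

If $X$ is Fano, with any polarization, only the data of $(X,H)$ enter. In general we choose a chain of blow-ups and blow-downs starting at $X$, and the same data for its members and centers enter too. We do not prove that this dependence can be removed.

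\begin{remark}\label{pg}
If $H^2(\cO_X)\neq0$, the trace gives a surjective cosection on the spaces of pairs which define Joyce's classes. All classes of positive rank then vanish by \cite{KL}, and Theorem \ref{main} is trivial. We do not treat reduced classes. \emph{From now on $H^2(\cO_X)=0$}, a birationally invariant condition. The virtual class in rank $1$ is then the product of the virtual class of a Hilbert scheme with the fundamental class of finitely many copies of $\Pic^0(X)$.
\end{remark}

\subsection{Outline.} The method of \cite{FT,Ka} crosses walls in tilt stability. If $X$ contains a surface $S$ with $K_X\cdot H\cdot S\geq0$, sheaves on $S$ can appear on these walls and have $\Ext^3\neq0$. No virtual class is then available. We therefore change $X$.

\begin{definition}\label{positive}
Let $R\geq1$. A polarized $3$-fold $(X,H)$ is \emph{$R$-positive} if
\begin{enumerate}
\item[(P1)] there is $\epsilon_0>0$ with $-K_XHS\geq\epsilon_0H^2S$ for all effective divisors $S$;
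\item[(P2)] $(K_X^2H)\,H^3>-\frac1{2R^2}(K_XH^2)^2$.
\end{enumerate}
\end{definition}

A Fano $3$-fold is $R$-positive for all $H$ and $R$. In Theorem \ref{ext} we prove that on an $(r+2)$-positive $3$-fold all stacks met in the reduction of rank $r$ are quasi-smooth. Allowing $K_X^2H<0$ in (P2) is what lets us include conic bundles in the following result.

\begin{thm}\label{models}
\textit{For every $R$, every uniruled projective $3$-fold is birational to a smooth projective $3$-fold with an $R$-positive polarization.}
\end{thm}

Theorems \ref{models} and \ref{ext} are the main new ingredients. On the model we follow the strategy of \cite{FT,FT1}, using the inequality of \cite{LLPZ} and the wall-crossing formalism of Karpov and Moreira \cite{KM}. To travel between $X$ and its model we use the perverse coherent sheaves of Nakajima and Yoshioka \cite{NY}, which Koseki \cite{Ko} extended to centers of codimension $2$.

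\subsection{The contents of the paper.} Section \ref{prep} fixes notation, and Section \ref{wc} sets up the wall-crossing. Section \ref{mozg} proves quasi-smoothness, and Section \ref{reduction} carries out the rank reduction on positive $3$-folds. Section \ref{bl} treats blow-ups. Theorems \ref{models} and \ref{main} are proved in Section \ref{mod}. The Appendix inverts the Lie bracket with a line bundle.

\section{Preparation}\label{prep}

\subsection{Descendants and the Lie bracket}
A \emph{class} is a Chern character in $H^{even}(X,\mathbb Q)$. We write $K=K_X$, and $\mathfrak M$ for the derived stack of perfect complexes on $X$. An open substack is quasi-smooth if its objects have $\Ext^i(E,E)=0$ for $i\notin[0,2]$.

Let $\mathbb D$ be the free supercommutative algebra on the symbols $\ch_k(\gamma)$, linear in $\gamma$, of degree $2k+\deg\gamma-6>0$. Given a class $u$, a symbol of degree $0$ means the number $\int_X\ch_k(u)\gamma$, and one of negative degree means $0$. The derivation $\partial\ch_k(\gamma)=\ch_{k-1}(\gamma)$ then depends on $u$, and its kernel consists of the descendants of weight $0$. Let $\mathbb L_u$ be the dual of the part of $\ker\partial$ of degree $2-2\chi(u,u)$. Virtual classes define elements of $\mathbb L_u$.

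Put $Q(u,u')=\chi(u,u')+\chi(u',u)$. Joyce's Lie bracket $\mathbb L_u\otimes\mathbb L_{u'}\to\mathbb L_{u+u'}$ has the form (see \cite{Joy,BLM})
\begin{equation}\label{bracket}
\langle[\phi,\psi],D\rangle=\pm\operatorname{Res}_{z}\Bigl\langle\tilde\phi\otimes\tilde\psi,\ \sum_{i\geq0}z^{Q(u,u')-i}\,\theta_i\cdot\Sigma_z(D)\Bigr\rangle .
\end{equation}
Here $\tilde\phi,\tilde\psi$ are any homogeneous extensions to $\mathbb D$, and $\Sigma_z$ is the ring homomorphism $\ch_k(\gamma)\mapsto\ch_k(\gamma)\otimes1+1\otimes e^{z\partial}\ch_k(\gamma)$. The element $\theta_i\in\mathbb D\otimes\mathbb D$, of degree $2i$, is the $i$-th Chern class of the symmetrized $\Ext$ complex, and $\theta_0=1$.

\subsection{Some notation}\label{notation}
For a class $u$ put
\[(r,c,s,d)=\Bigl(\ch_0,\ \frac{H^2\ch_1}{H^3},\ \frac{H\ch_2}{H^3},\ \frac{\ch_3}{H^3}\Bigr),\qquad \Delta=c^2-2rs .\]
These numbers have bounded denominators. The slope is $\mu=c/r$ if $r\neq0$, and $\sigma=s/c$ for sheaves of dimension $2$. We regard $u$ as the linear functional on cubic polynomials in $t$ with
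\[u(1)=r,\qquad u(t)=c,\qquad u(t^2)=2s,\qquad u(t^3)=6d .\]
Thus $\cO(n)=\cO(nH)$ is evaluation at $n$.

Let $\cA_b$ be the tilt of $\Coh X$ at $\mu=b$. For $w>b^2/2$, tilt stability on $\cA_b$ is given by $\nu_{b,w}=(s-wr)/(c-br)$, which is $+\infty$ if $c=br$. We take $b$ and $w$ rational.

Let $c-br>0$. The line through $(b,w)$ of gradient $\nu_{b,w}(u)$ meets the parabola $w=b^2/2$ over two points $x<b<y$. We call $[x,y]$ the \emph{chord} of $u$, and put $\beta=\frac{x+y}2=\nu_{b,w}(u)$ and $\alpha=\frac{y-x}2$. For any class $u'$ of finite slope,
\begin{equation}\label{q}
u'\bigl((t-x)(t-y)\bigr)=2\,u'(t-b)\,\bigl(\nu_{b,w}(u')-\beta\bigr).
\end{equation}
In particular $u(f)=m_+f(y)-m_-f(x)$ for quadratic $f$, where $m_+=u(t-x)/2\alpha$ and $m_-=u(t-y)/2\alpha$. We call $m=m_++m_-$ the \emph{mass}. One has
\begin{equation}\label{mass}
r=m_+-m_-,\qquad u(t-\beta)=\alpha m,\qquad \Delta=4\alpha^2m_+m_-=\alpha^2(m^2-r^2).
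\end{equation}
Suppose $\Delta\geq0$. Then $m_\pm\geq0$, so $y\leq\mu$ if $r>0$ and $\mu\leq x$ if $r<0$. In both cases
\begin{equation}\label{product}
(\mu-x)(\mu-y)=\Delta/r^2 ,
\end{equation}
while $x+y=2\sigma$ if $r=0$. Hence \emph{as $w$ increases, the chord of $u$ grows and its mass does not increase}.

\subsection{Tilt-semistable objects}\label{tilt}
We use the following standard facts, see \cite{BMT,BMS} and \cite[Section 1]{FT1}.

A semistable object of finite slope has $\Delta\geq0$ and no subobject of infinite slope. It lies in the heart, and is semistable, at every point of its line above the parabola. The numerical walls of a class are locally finite, and along a vertical line there is an uppermost one. Above it, that is, at \emph{large volume}, the semistable objects of finite slope are as follows. For $r>0$ they are the torsion-free sheaves which are semistable for the lexicographic order on $(c/r,s/r)$. For $r=0$ they are the $\sigma$-semistable sheaves of pure dimension $2$. For $r<0$ they have $\mathcal H^{-1}$ reflexive and slope semistable, and $\dim\mathcal H^0\leq1$. Line bundles numerically equivalent to $\cO(n)$, and their shifts, have no walls.

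Membership in $\cA_b$ and semistability are open conditions, and semistable objects of a given class and finite slope are bounded. For a family in $\cA_b$ over a discrete valuation ring, a filtration of the generic fiber extends to the family. See \cite[Section 4]{PT} and \cite[Sections 11 and 25]{BLMNPS}.

\begin{theorem}[Li, Liu, Perry and Zhao]\label{llpz}
For every smooth polarized $3$-fold there is a constant $\mathsf C$ such that the class $u$ of any semistable object of finite slope, with chord $[x,y]$, satisfies
\begin{equation}\label{bg}
u\bigl((t-x)(t-y)(t-z)\bigr)\leq\mathsf C\,u(t-\beta).
\end{equation}
The left side does not depend on $z$.
\end{theorem}

This is \cite[Theorem 1.1]{LLPZ} at the point of the line over $\beta$, together with $\sqrt\Delta\leq u(t-\beta)$.

\begin{lemma}\label{bounds}
a) Slope semistable pure sheaves of dimension $\geq2$, with fixed $(r,c,s)$ and with $d$ bounded below, form a bounded family. In particular $d$ is bounded above.

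b) Let $E$ be semistable at large volume with $(r,c)=(-1,0)$. Then $s\geq0$, with equality only if $E=L[1]$ for a numerically trivial line bundle $L$. Moreover $d$ is bounded above in terms of $s$.
\end{lemma}

\begin{proof}
Part a) follows from \cite[Theorem 4.4]{La}, see \cite[Section 4]{PT}. Part b) is the relation with stable pairs found in \cite{To}. We have a triangle $L[1]\to E\to F$ with $L$ a line bundle and $\dim F\leq1$. Then $sH^3=-\frac12Hc_1(L)^2+H\ch_2(F)$, and both terms are non-negative. So $s$ leaves finitely many possibilities for $c_1(L)$ and $\ch_2(F)$.

No non-zero subsheaf of $F$ lifts to $E$. Hence $F$ is pure of dimension $1$ or zero, which settles the case $s=0$. For the same reason the extension class, a section of $F^D=\mathcal Ext^2(F,L)$, has cokernel of dimension $0$. Thus $\chi(F^D)\geq\chi(\cO_Z)$ for a Cohen-Macaulay curve $Z$ of bounded degree. This bounds $\chi(F^D)=-\chi(F\otimes L^{-1}\otimes K)$ from below.
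\end{proof}

\section{Wall-crossing}\label{wc}

\subsection{The results of Karpov and Moreira}
Let $\mathbb K$ be the rational $K$-homology of the rigidification of $\mathfrak M$, formed with topological $K$-theory as in \cite[Appendix A]{KM}. The Hall product of \cite{KM} involves only direct sums, scalar automorphisms and the $\Ext$ complex, so we push all classes forward from the various hearts to $\mathfrak M$.

Let $\cA$ be $\Coh X$, a heart $\cA_b$, or the heart $\cP$ of Section \ref{bl}. Let $\cS\subset\cA$ be closed under extensions and direct summands. The \emph{parts} of a class $u$ are the classes of the non-zero summands of the objects of $\cS$ of class $u$. We say that $\cS$ is \emph{admissible} in class $u$ if, for each part $u'$, its objects of class $u'$ form an open quasi-smooth substack $\mathfrak S(u')\subset\mathfrak M$ of finite type. There are then finitely many parts.

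Suppose that, for all $T$, pushforward along $\mathfrak S(u)\times T\to T$ takes perfect complexes restricted from $\mathfrak M\times T$ to perfect complexes. These functors then define $\delta^\cS_u\in\mathbb K$, and we say that $\delta_u^\cS$ \emph{exists}. Put $\delta^\cS=1+\sum\delta_u^\cS$ and $\sum\varepsilon^\cS_u=\log\delta^\cS$. A \emph{homological lift} of $\phi\in\mathbb K$ is a homology class against which $\phi(V)$ is the integral of $\ch(V)\operatorname{Td}(\mathbb T^{vir})$, also in families. We require it to have the virtual dimension.

\begin{theorem}[{\cite[Theorems A and E, Section 8, Appendix A]{KM}}]\label{km}\
\begin{enumerate}
\item[a)] $\mathbb K$ has an associative product $*$, for which $\delta_{u_1}*\cdots*\delta_{u_k}$ is the contribution to the non-abelian localization formula of a stratum with center $\prod\mathfrak S_i(u_i)$.
\item[b)] Joyce's bracket of two homological lifts is a lift of the commutator. Two lifts of the same class define the same element of $\mathbb L_u$.
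\item[c)] For Gieseker semistable sheaves with $\Ext^3(E,E)=0$, the classes $\delta_u$ exist, and Joyce's classes are lifts of the $\varepsilon_u$. Without strictly semistable sheaves they are the usual virtual classes.
\end{enumerate}
\end{theorem}

We say that an admissible $\cS$ is \emph{tame} in class $u$ if, for every part $u'$, the class $\delta^\cS_{u'}$ exists and $\varepsilon^\cS_{u'}$ has a homological lift. The lift defines $\e_u^\cS\in\mathbb L_u$. If there are no objects of class $u$, then $\e_u^\cS=0$.

\subsection{Non-abelian localization}
Stacks of slope or tilt semistable objects need not have good moduli spaces: the closed point $\cO\oplus I_p$ has a non-reductive stabilizer. We will instead propagate tameness across walls.

Let $\cW$ be admissible, with admissible subcategories $\cS_\tau$ indexed by a totally ordered set, the index being determined by the class. Suppose that every object of $\cW$ has a canonical filtration with quotients in $\cS_{\tau_1},\ldots,\cS_{\tau_k}$, where $\tau_1>\cdots>\tau_k$. Its \emph{type} is the sequence of classes of the quotients. Suppose also that the types are partially ordered so that the following holds.
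\begin{enumerate}
\item[(M)] If $E\in\cW$ has a filtration in $\cA$ with the classes of a given type, then the type of $E$ is at least the given one, with equality only if this filtration is the canonical one.
\end{enumerate}
For Harder-Narasimhan filtrations, (M) holds for the order by polygons, with ties broken by the Hilbert polynomials of the steps.

\begin{proposition}\label{wall}
$\cW$ is tame in class $u$ if and only if all $\cS_\tau$ are tame in all parts of $u$ in $\cW$. In that case $\delta^\cW=\prod_\tau\delta^{\cS_\tau}$ in these classes, with $\tau$ decreasing from left to right.
\end{proposition}

\begin{proof}
\textbf{Step 1.} There are finitely many types in class $u$. Take a maximal one, and let $\mathfrak F$ be the stack of filtered objects with quotients $(G_i)$ in $\mathfrak Z=\prod\mathfrak S_{\tau_i}(u_i)$. By (M), any filtration with these classes of an object of $\mathfrak W(u)$ is canonical. So $\mathfrak F$ is open and closed in the stack of filtered points of $\mathfrak W(u)$, and $\mathfrak F\to\mathfrak W(u)$ is injective on points. It is unramified, because a non-zero map $G_i\to G_j$ with $i<j$ would give a second filtration of $\bigoplus G_i$. It is proper, because filtrations extend over discrete valuation rings. Hence $\mathfrak F$ is a closed $\Theta$-stratum with center $\mathfrak Z$. Removing it and repeating gives a $\Theta$-stratification.

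\textbf{Step 2.} Let $V$ be a perfect complex on $\mathfrak M\times T$, and consider one stratum. We use the form in which the quasi-smooth localization theorem is proved in \cite[Section 5]{HL1} and \cite{HL2}. The pushforward to $T$ of the local cohomology of $V$ along $\mathfrak F$ has a functorial filtration, whose graded object is the pushforward from $\mathfrak Z\times T$ of
\[V\otimes\operatorname{Sym}\bigl(\mathsf L^-\oplus(\mathsf L^+)^\vee\bigr)\otimes\det(\mathsf L^+)^\vee[-\rk\mathsf L^+].\]
Here $\mathsf L^\pm$ are the parts of the cotangent complex of positive and negative weight. Only weight $0$ contributes, so the filtration is finite, of length bounded in terms of the weights of $V$. No good moduli space is involved. The complexes $\mathsf L^\pm$ are built from $\Ext$ complexes, so they extend to $\mathfrak M^k$.

If all $\delta_{u_i}$ exist, this pushforward is therefore perfect, and by additivity it induces $\delta_{u_1}*\cdots*\delta_{u_k}$. By the local cohomology triangle, $\delta$ exists before the removal of $\mathfrak F$ if and only if it exists afterwards, and the two classes differ by this product.

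\textbf{Step 3.} Induction over the parts of $u$ gives the statements about $\delta$. By the Baker-Campbell-Hausdorff formula, $\varepsilon^\cW_u-\sum_\tau\varepsilon_u^{\cS_\tau}$ is a Lie polynomial in the $\varepsilon^{\cS_\tau}_{u'}$ for proper parts $u'$. Theorem \ref{km} b) now gives the statement about lifts.
\end{proof}

Suppose that $\cW$ carries the Harder-Narasimhan filtrations of two stability conditions, one of which is tame. Then so is the other, and equating the two products gives
\begin{equation}\label{lie}
\e'_u=\sum_{u_1+\cdots+u_k=u}\widetilde U(u_1,\ldots,u_k)\,[[\ldots[\e_{u_1},\e_{u_2}],\ldots],\e_{u_k}].
\end{equation}
The coefficients are those of \cite{Jo} and depend only on the two orders. The term with $k=1$ is $\e_u$, and a pair whose order is reversed contributes $\pm[\e_{u_1},\e_{u_2}]$.

\subsection{The case of sheaves}

\begin{proposition}\label{sheaves}
Let $H$ be ample with $KH^2<0$. In each of the following lists, all the notions of semistability are tame, and the classes $\e_u$ of any one are Lie polynomials in those of any other.
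\begin{enumerate}
\item[a)] For torsion-free sheaves: Gieseker, slope and large volume semistability for $H$, and slope semistability for any $H'$ with $KH'^2<0$ which is ample, or is the pullback of an ample class under the blow-up of a smooth curve.
\item[b)] For sheaves of pure dimension $2$, if (P1) holds: Gieseker semistability and $\sigma$-semistability.
\end{enumerate}
\end{proposition}

\begin{proof}
a) Gieseker and large volume stability refine slope stability, so Theorem \ref{km} c) and Proposition \ref{wall} apply to them. To reach $H'$ we use slope stability for the curve classes $\gamma_\tau=(1-\tau)H'^2+\tau H^2$, $0\leq\tau\leq1$. As $K\gamma_\tau<0$, the stacks are quasi-smooth. It remains to see that they have finite type and that each class has finitely many walls. We argue as in \cite[Section 6]{GRT}.

For each $\tau$ there is an ample $A$ with $AD^2<0$ for all non-zero $D\in\gamma_\tau^\perp$. Indeed, the forms $HD^2$ and $H'D^2$ are non-degenerate of signature $(1,\rho(X)-1)$. This settles $\tau=1$, and also $\tau=0$ with $A$ close to $H'$. For such a form, $\langle h,h'\rangle\langle D,D\rangle<2\langle h,D\rangle\langle h',D\rangle$ whenever $h,h'$ lie in the open positive cone and $D\neq0$. For $0<\tau<1$, rescale so that $\gamma_\tau=H^2+H'^2$, and add the inequalities
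\[(H^2H')(HD^2)<2(H^2D)(HH'D),\qquad(HH'^2)(H'D^2)<2(H'^2D)(HH'D).\]
This shows that $A=(H^2H')H+(HH'^2)H'$ works.

The same $A$ works, uniformly, on the convex hull of $A^2$ and a short segment around $\gamma_\tau$. Let $E$ be semistable at a point of this hull, and move the point towards $A^2$. At the first wall, $E$ is an extension of semistable sheaves $E',E''$ of equal slope. With $\mathsf D=\ch_1^2-2r\ch_2$ and $D=c_1(E')/r'-c_1(E'')/r''$,
\[\frac{A\,\mathsf D(E)}r=\frac{A\,\mathsf D(E')}{r'}+\frac{A\,\mathsf D(E'')}{r''}-\frac{r'r''}r\,AD^2 .\]
By Bogomolov's inequality at $A^2$ and induction on the rank, all three terms are non-negative. So the classes $D$ which arise, here and for the factors, lie in a finite set. This gives finitely many walls. It also bounds the maximal $A$-slope of $E$, which gives boundedness by \cite{La}.

b) Use the slopes
\begin{equation}\label{twisted}
\sigma_\tau=\sigma-\tau\,\frac{KH\ch_1}{2H^2\ch_1},\qquad0\leq\tau\leq1 .
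\end{equation}
Gieseker stability refines $\sigma_1$. The difference $\sigma_\tau-\sigma$ is bounded on all sheaves of dimension $2$. So the semistable sheaves of a class are bounded uniformly in $\tau$, and there are finitely many walls. By (P1), tensoring with $K$ strictly lowers $\sigma_\tau$ on every such sheaf. Hence $\Hom(E,E\otimes K)=0$ for semistable $E$.
\end{proof}

\section{A vanishing theorem of Mozgovoy type}\label{mozg}

When $-K$ is a positive multiple of $H$, the following vanishing is \cite[Section 5]{Ka}, which adapts an argument of Mozgovoy \cite{Mo} for del Pezzo surfaces. In our setting we restrict to long chords and bounded mass.

\begin{thm}\label{ext}
\textit{Let $(X,H)$ be smooth and $R$-positive. There is $\alpha_0$ such that every tilt-semistable $E$ of finite slope, with $\alpha\geq\alpha_0$ and mass at most $R$, has $\Ext^i(E,E)=0$ for $i\geq3$.}
\end{thm}

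Put
\[\kappa=-\frac{KH^2}{H^3}>0,\qquad\kappa'=\frac{K^2H}{H^3},\qquad\lambda(u)=c(u)-\frac{KH\ch_1(u)}{KH^2},\qquad\vartheta=\sqrt{1+\frac1{2R^2}} .\]

\begin{lemma}\label{lambda}
Let $G$ be $\nu_{b,w}$-semistable.

a) $\lambda(G)\leq\vartheta\sqrt{\Delta(G)}$.

b) If $G$ has finite slope and mass at most $R$, then $\lambda(G)<G(t-\beta)$.
\end{lemma}

\begin{proof}
a) For a sheaf of dimension $2$, (P1) gives $\lambda<c=\sqrt\Delta$. For a slope semistable torsion-free sheaf, write $\ch_1=cH+D$ and $-K=\kappa H+D'$ with $H^2D=H^2D'=0$. Then $\lambda=-HDD'/\kappa H^3$. Bogomolov's inequality gives $-HD^2\leq\Delta H^3$, and (P2) says $-HD'^2<\vartheta^2\kappa^2H^3$. The Hodge index theorem and Cauchy-Schwarz give $|\lambda|\leq\vartheta\sqrt\Delta$. Adding a sheaf of dimension $\leq1$ to a class of negative rank preserves $\lambda$ and does not decrease $\Delta$. This proves a) at large volume and for objects of infinite slope.

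Otherwise raise $w$ to the first wall of $G$. There $G$ is an extension of semistable objects with the same chord and smaller $c-br$. As $\sqrt\Delta=2\alpha\sqrt{m_+m_-}$ is superadditive on such objects, a) follows by induction on $c-br$.

b) If $r\neq0$, then \eqref{mass} gives $\sqrt\Delta\leq G(t-\beta)\sqrt{1-R^{-2}}$, and a) suffices. If $r=0$, then $\beta$ and $G(t-\beta)=c$ do not depend on $w$. At large volume we use (P1). Otherwise we decompose $G$ at its first wall. The factors have mass at most $R$, so the same induction applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ext}]
\textbf{Step 1.} Let $[x,y]$ be the chord of $E$, and put $q(u)=u((t-x)(t-y))$. If $\alpha>\kappa$, then $E$ lies in $\cA_\beta$ and in $\cA_{\beta+\kappa}=\cA_\beta\otimes K^{-1}$. So $E$ and $E\otimes K$ lie in the same heart, and $\Ext^{>3}(E,E)=0$ by Serre duality.

Suppose that $I\neq0$ is the image in $\cA_\beta$ of a map $E\to E\otimes K$. Then $I\otimes K^{-1}$ is a subobject of $E$ in $\cA_{\beta+\kappa}$. So it is not a sheaf of dimension $0$, and $q(I\otimes K^{-1})\leq0$ by \eqref{q}.

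Let $G$ be a Harder-Narasimhan factor of $I$ at the point of the line of $E$ over $\beta$. Since $I$ is a quotient of $E$, the numbers
\[p=G(t-\beta)/\alpha,\qquad z=q(G)/\alpha^2\]
satisfy $0\leq p\leq R$ and $z\geq0$. With $r=\rk G$, direct computation gives
\begin{equation}\label{twist}
\frac{\Delta(G)}{\alpha^2}=p^2-r^2-rz,\qquad
\frac{q(G\otimes K^{-1})}\alpha=\alpha z+2\kappa\Bigl(p-\frac{\lambda(G)}\alpha\Bigr)+\frac{r\kappa'}\alpha .
\end{equation}
The last expression vanishes if $G$ is a sheaf of dimension $0$. We show that it is positive otherwise, which is a contradiction.

\textbf{Step 2.} From $\Delta(G)\geq0$ we get $|r|\leq p+z$. Also $\sqrt{\Delta(G)}\leq\alpha(p+z)$. If $z\geq\frac12$, Lemma \ref{lambda} a) bounds the last two terms of \eqref{twist} below by a constant times $-z$. So the sum is positive for large $\alpha$.

Let $z<\frac12$ and $r\neq0$. Then $|r|\leq R+1$ and $0\leq\Delta(G)/\alpha^2\leq p^2-\frac12\leq p^2(1-\frac1{2R^2})$. By Lemma \ref{lambda} a),
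\[p-\frac{\lambda(G)}\alpha\geq\frac1{\sqrt2}\Bigl(1-\sqrt{1-\tfrac1{4R^4}}\Bigr)>0,\]
and again the sum is positive for large $\alpha$.

Finally let $r=0$. If $p=0$, then $G$ is a sheaf of dimension $1$, so $\lambda(G)=0$ and $z>0$. If $p>0$, the chord $[x',y']$ of $G$ satisfies $(\beta-x')(y'-\beta)=\alpha^2$, so its length is at least $2\alpha$. Hence $G$ has mass at most $p\leq R$, and Lemma \ref{lambda} b) gives $\lambda(G)<c(G)=\alpha p$.
\end{proof}

\section{The rank reduction}\label{reduction}

In this section $\e_u$ denotes the class at large volume. Implied constants do not depend on $n$.

\subsection{Trees}
Fix $b$. Call a class \emph{allowed} at $w$ if $c-br>0$, $\Delta\geq0$, and \eqref{bg} holds for its chord at $(b,w)$. A \emph{tree} from $(u,w_0)$ is defined recursively as one of the following:
\begin{itemize}
\item the single \emph{leaf} $u$, if $u$ is the class of an object semistable at large volume;
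\item a height $w\geq w_0$, a decomposition $u=u_1+\cdots+u_k$, $k\geq2$, into classes allowed at $w$ with equal $\nu_{b,w}$, and a tree from each $(u_i,w)$.
\end{itemize}
Let $\Delta(u)\geq0$, and let $[x_0,y_0]$ be the chord of $u$ at $w_0$. By Subsection \ref{notation}, chords grow and masses do not increase as we move away from the root. So leaves of positive rank have $\mu\geq y_0$, and leaves of negative rank have $\mu\leq x_0$. Therefore the leaves $u_i$ satisfy
\begin{equation}\label{leaves}
u(t-y_0)=\sum u_i(t-y_0),\qquad
u_i(t-y_0)\geq\begin{cases}0,&r_i>0,\\ 1/H^3,&r_i=0,\\ |r_i|(y_0-x_0),&r_i<0.\end{cases}
\end{equation}

Composing the terms of \eqref{lie} along a tree $T$ gives a Lie polynomial $\e_T$ in the classes of its leaves. We set $\e_T=0$ unless the heights increase strictly from $w_0$. It also vanishes if the vectors $(r,c,s)$ at some vertex are all proportional, since no order changes there.

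\begin{proposition}\label{trees}
Let $(X,H)$ be $R$-positive. Suppose that $u$ has $\Delta\geq0$, and that at $w_0$ it has $\alpha\geq\alpha_0$, has mass at most $R$, and violates \eqref{bg}. Suppose that every leaf of negative rank, in every tree from $(u,w_0)$, is $-[\cO(-n)]$. Then
\begin{equation}\label{treesum}
\sum_T\e_T=0,
\end{equation}
and the sum has finitely many non-zero terms.
\end{proposition}

\begin{proof}
Each class has finitely many numerical walls above $w_0$, and $c-br$ drops at each vertex. So the trees which contribute have finitely many possibilities for $(r,c,s)$ of their leaves. Their values of $d$ have a fixed sum, so Lemma \ref{bounds} leaves finitely many classes.

Let $u'$ occur in a tree at height $w'$, and let $w>w'$ be generic. We show by induction on $c-br$ that $\nu_{b,w}$-semistability is tame in class $u'$, and that its class is the sum of the $\e_T$ over the trees from $(u',w)$.

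The class of a semistable object has at least one tree: raise $w$ and take Harder-Narasimhan factors at each wall, which are allowed by Theorem \ref{llpz}. Hence the parts of $u'$, at any height above $w'$, also occur in trees from the root. By Theorem \ref{ext} all their stacks are quasi-smooth. Tameness at large volume follows from Proposition \ref{sheaves}. For $-[\cO(-n)]$ it follows from Lemma \ref{bounds} b), since the moduli space is a union of copies of $\Pic^0(X)$.

Now cross the walls of $u'$ downwards, using Proposition \ref{wall} and \eqref{lie}. A term containing a class with no tree is zero, and the inductive hypothesis applies to the remaining terms. This proves the claim. Just above $w_0$ there is no semistable object of class $u$, which gives \eqref{treesum}.
\end{proof}

\subsection{Lowering a positive rank}
Let $v$ have rank $r>0$ and slope $\mu$, and be the class of a sheaf which is semistable at large volume. Following \cite{FT}, put $v_n=v-[\cO(-n)]$ for $n\gg0$.

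Write $\bar\Delta=\Delta(v)/r^2$, and fix a rational $A$ with $r(A-2\bar\Delta)>\mathsf C(r+1)/2$. Put $y_0=\mu-A/n$, and define $x_0$ by $v_n((t-x_0)(t-y_0))=0$. Then
\[x_0=-n+r(A-\bar\Delta)/n+O(n^{-2})>-n .\]
Let $(b,w_0)$ be the point of this line with $b=(x_0+y_0)/2$. There $m_+\to r$ and $m_-\to1$ as $n\to\infty$. Moreover
\[v_n\bigl((t-x_0)(t-y_0)(t+n)\bigr)=r(A-2\bar\Delta)n+O(1),\qquad v_n(t-b)=\tfrac{r+1}2n+O(1).\]
So $v_n$ violates \eqref{bg} at $w_0$.

\begin{lemma}\label{negative}
On any smooth polarized $3$-fold, for $n\gg0$, suppose that a tree from $(v_n,w_0)$ has a leaf of negative rank. Then this leaf is $-[\cO(-n)]$, and all the other leaves have positive rank.
\end{lemma}

\begin{proof}
Both $v_n(t-y_0)$ and $y_0-x_0$ equal $n+\mu+O(1/n)$. By \eqref{leaves} and the bounded denominators, the negative leaf is unique, and has rank $-1$ and slope $-n$. All other leaves have $u_i(t-y_0)=O(1/n)$. So they have positive ranks, with sum $r$, and slope $\mu$.

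Consider a class $u'$ which branches off the path from the root to the negative leaf. Its chord at that vertex satisfies $-n\leq x$ and $y_0\leq y\leq\mu$. By \eqref{product}, $\Delta(u')/r(u')^2\leq(n+\mu)A/n$. So $s(u')$ is bounded.

Let $F$ be the direct sum of sheaves representing the positive leaves. It is slope semistable with bounded $s(F)$, so $d(F)$ is bounded above by Lemma \ref{bounds} a). If $E$ represents the negative leaf and $g=s(v)-s(F)$, then $E(n)$ has
\[(r,c,s,d)=\bigl(-1,\ 0,\ g,\ d(v)-d(F)+ng\bigr).\]
By Lemma \ref{bounds} b), $g\geq0$ and $ng$ is bounded above. Hence $g=0$, and $E(n)$ is the shift of a numerically trivial line bundle.
\end{proof}

There is exactly one tree with the two leaves $v$ and $-[\cO(-n)]$. Its vertex is the Joyce-Song wall $x=-n$, which lies above all walls of $v$. The order of the two classes is reversed there. In every other tree all leaves have rank less than $r$. So if $(X,H)$ is $(r+2)$-positive, \eqref{treesum} reads
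\begin{equation}\label{stepA}
[\e_v,\e_{-[\cO(-n)]}]=\text{a Lie polynomial in $\e_{-[\cO(-n)]}$ and the $\e_u$ with $0\leq\rk u<r$}.
\end{equation}

\subsection{From rank $0$ to rank $1$}
We use the dual of the construction of \cite{FT1}, so that only sheaves occur. Let $v$ be the class of a $\sigma$-semistable sheaf of dimension $2$, with invariants $(0,c,s,d)$, and put $v^n=v+[\cO(n)]$. Take the chord
\[x_0=0,\qquad y_0=\frac{n^2+2s}{n+c}=n-c+O(1/n),\]
and the point $(b,w_0)$ of its line with $b=y_0/2$. The mass tends to $1$. Since $v^n(t(t-y_0)(t-n))=cn^2+O(n)$, the class $v^n$ violates \eqref{bg} at $w_0$.

\begin{lemma}\label{zero}
For $n\gg0$, every tree from $(v^n,w_0)$ has one leaf of rank $1$, and its other leaves have rank $0$. If one of the latter has degree $c_i\geq c$, then the leaves are $v+k[pt]$ and $[\cO(n)]-k[pt]$ for some $k\geq0$.
\end{lemma}

\begin{proof}
We have $v^n(t-y_0)=2c+O(1/n)$. By \eqref{leaves} there is no negative leaf, and the leaves of rank $0$ have bounded total degree. Consider the classes which branch off the path from the root to the leaf of rank $1$. Each is a sum of leaves with equal $\sigma$, so it is the class of a $\sigma$-semistable sheaf. All chords along the path satisfy $x\leq0$ and $y_0\leq y\leq n+c$.

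Suppose that a branch $v_1$ of degree $c_1\geq c$ leaves the path at a vertex with chord $[x,y]$. Let $v_1,\ldots,v_l$ be all the branches at or below this vertex, and let $u=v^n-\sum v_i$ be the class of rank $1$ which continues. Put
\[\bar t=t-n,\qquad\rho_i=n-\sigma(v_i),\qquad\rho=\rho_1=n-\tfrac{x+y}2,\qquad g=-\tfrac12u(\bar t^{\,2}).\]
Then $n/2-O(1)\leq\rho_i\leq\rho+O(1)$ and $u(\bar t)=O(1)$. Hence $2g=\Delta(u)-u(\bar t)^2\geq-O(1)$. Evaluating $v^n$ on $\bar t^{\,2}$ gives
\begin{equation}\label{second}
cn=\sum c_i\rho_i+g+O(1).
\end{equation}
In particular $\rho\leq n+O(1)$ and $g\leq c(n-\rho)+O(1)$.

Inequality \eqref{bg} for $u$, with $z=n$, gives $u(\bar t^{\,3})\leq4\rho g+O(n)$. Lemma \ref{bounds} a), applied to a twist of $v_i$ with $0\leq\sigma<1$, gives $v_i(\bar t^{\,3})\leq3c_i\rho_i^2+O(1)$. Evaluating $v^n$ on $\bar t^{\,3}$ and using \eqref{second}, we get
\[3cn^2\leq3\rho(cn-g)+4\rho g+O(n),\qquad\text{so}\qquad3c(n-\rho)\leq g+O(1).\]
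The two bounds on $g$ force $n-\rho=O(1)$ and $g=O(1)$. Now \eqref{second} gives $l=1$ and $c_1=c$.

Thus $u$ has slope $n$, and $\Delta(u)=2g$ is bounded. By \eqref{product}, $u(t-y)=O(1/n)$. So no further branch occurs, and $u$ is the class of a torsion-free sheaf. We have $s(v_1)=s+g$ and
\[v_1(t^3)+u(\bar t^{\,3})=v(t^3)+6ng .\]
The left side is bounded above by Lemma \ref{bounds} a), so $g=0$. A torsion-free sheaf of rank $1$ and slope $n$ with $\Delta=0$ has class $[\cO(n)]-k[pt]$ with $k\geq0$. Finally, a leaf of degree at least $c$ must be the whole branch $v_1$.
\end{proof}

The tree with $k=0$ occurs once, with chord $[2\sigma(v)-n,n]$. So if $(X,H)$ is $2$-positive, \eqref{treesum} reads
\begin{equation}\label{stepB}
[\e_v,\e_{[\cO(n)]}]=\text{a Lie polynomial in classes $\e_u$},
\end{equation}
where each $u$ has rank $1$, or has rank $0$ and $c(u)<c$, or equals $v+k[pt]$ with $k>0$.

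\begin{proposition}\label{onmodel}
Let $r\geq1$, and let $(X,H)$ be smooth and $(r+2)$-positive. Then Joyce's classes of torsion-free sheaves of rank at most $r$, and of sheaves of pure dimension $2$, are universal expressions in the classes of rank $1$.
\end{proposition}

\begin{proof}
By Proposition \ref{sheaves} we may work at large volume. In \eqref{stepA} and \eqref{stepB} respectively, Riemann-Roch gives
\[Q(v,-[\cO(-n)])=\tfrac12\rk(v)\,KH^2\,n^2+O(n),\qquad Q(v,[\cO(n)])=KH\ch_1(v)\,n+O(1).\]
Both tend to $-\infty$, the second by (P1). So Proposition \ref{inv} recovers $\e_v$ from the bracket. For rank $0$ we apply \eqref{stepB}, by induction on $c$ and then descending induction on $d$, which is bounded above. For rank at least $2$ we apply \eqref{stepA} and induction on the rank.
\end{proof}

\subsection{From rank $1$ to stable sheaves of dimension $2$}
This step needs no positivity beyond $KH^2<0$. The geometry is that of \cite{FT0}.

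\begin{proposition}\label{stable}
Let $KH^2<0$, let $v$ be the class of a torsion-free sheaf of rank $1$, and let $n\gg0$. Every Gieseker semistable sheaf $E$ of class $v_n$ is stable and has $\Ext^3(E,E)=0$. The virtual class of their moduli space defines the element $\pm[\e_v,\e_{-[\cO(-n)]}]$ of $\mathbb L_{v_n}$.
\end{proposition}

\begin{proof}
Let $G$ be a $\sigma$-semistable sheaf of degree $c$. On chords with $2\alpha>c$ it has $m_-<1$. So it has no factor of negative rank there, and hence no wall. By \eqref{bg},
\[G\bigl((t-\sigma(G))^3\bigr)\leq c^3/4+\mathsf Cc .\]
Let $E$ have class $v_n$ and be semistable for one of the slopes \eqref{twisted}. Its degree is $c=n+O(1)$, and $E((t-\sigma(E))^3)=c^3/4+O(n)$. Its $\sigma$-stable factors have slopes $\sigma(E)+O(1)$, so their degrees satisfy $c^3\leq\sum c_i^3+O(n)$. With two or more factors, $c^3-\sum c_i^3$ would be at least a positive constant times $n^2$. So $E$ is $\sigma$-stable. Applying this to sums of Jordan-H\"older factors shows that no $\sigma_\tau$ has strictly semistable sheaves of class $v_n$. Hence there is no wall in $\tau$, and Gieseker semistability coincides with stability for every $\sigma_\tau$.

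A tree from $(v_n,w_0)$ with no negative leaf has leaves of rank $0$ and equal slope, so it is a single leaf. By Lemma \ref{negative}, the only other tree has leaves $v$ and $-[\cO(-n)]$. So every tilt-semistable object of class $v_n$ above $w_0$ is an extension of some $L[1]$, with $L\equiv\cO(-n)$, by a torsion-free sheaf $F$ of class $v$. For $i\geq3$ the groups $\Ext^i$ among $F$ and $L[1]$ vanish, by $KH^2<0$ and Serre vanishing. This replaces Theorem \ref{ext} in the proof of Proposition \ref{trees}, and tameness at large volume is Theorem \ref{km} c). Now \eqref{treesum} is the claim.
\end{proof}

\section{Blow-ups}\label{bl}

Let $\pi\colon Y\to X$ be the blow-up of a smooth connected curve $C$, with ideal $I$ and exceptional divisor $S$. Let $H$ be ample on $X$ with $K_XH^2<0$. Write $\e^X_u$ and $\e^Y_u$ for the classes of slope semistable sheaves with respect to $H$ and $\pi^*H$. They exist by Proposition \ref{sheaves}.

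\begin{proposition}\label{bir}
For each $r>0$, the classes $\e^X_u$ of rank $r$ and the classes $\e^Y_u$ of rank $r$ are universal expressions in one another.
\end{proposition}

The proof follows the chain of $m$-stabilities of \cite{NY,Ko}.

\subsection{Perverse coherent sheaves}
For $E\in D^b(Y)$ put $E_j=R\pi_*E(jS)$. Let $\cP$ be the category of those $E$ for which $E_0$ and $E_1$ are sheaves. By \cite[Section 3]{VdB} it is a heart, equivalent to the category of pairs of coherent sheaves with maps $E_0\to E_1$ and $I\otimes E_1\to E_0$ whose composites are the multiplication maps. Locally on $X$, the Koszul complex of two generators of $I$ gives triangles
\begin{equation}\label{koszul}
E_{j+1}\to E_j^{\oplus2}\to E_{j-1}.
\end{equation}

The objects with $E_1=0$ form a Serre subcategory $\cC\simeq\Coh C$. They are the pullbacks $\Phi(G)$ to $S$ of sheaves $G$ on $C$. The objects with $E_0=E_1$ are the $L\pi^*E_0$. Both $\Phi$ and $L\pi^*$ are fully faithful on derived categories, so they identify the corresponding derived stacks.

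Fix $\mu$, and let $\cW\subset\cP$ consist of the objects for which $E_1$ is zero, or torsion-free and semistable of slope $\mu$. Each $E\in\cW$ has a maximal subobject and a maximal quotient in $\cC$, namely
\[E'=\ker(E_0\to E_1),\qquad E''=\operatorname{coker}(I\otimes E_1\to E_0).\]
Let $\cT_0=\{E\in\cW:E'=0\}$ and $\cT_j=\cT_0\otimes\cO(jS)$. By \eqref{koszul} for $j=1$, we have $\cT_{-1}=\{E\in\cW:E''=0\}$.

Let $\cC_+$ and $\cC_-$ consist of the sheaves on $C$ with Harder-Narasimhan slopes in $(0,+\infty]$ and in $(-\infty,0]$ respectively. Put
\[\cW_+=\{E\in\cW:E''\in\cC_+\},\qquad\cW_-=\{E\in\cW:E'\in\cC_-\},\qquad\cW_0=\cW_+\cap\cW_- .\]

\begin{lemma}
The categories $\cW_\pm$, $\cW_0$, $\cT_0$ and $\cT_{-1}$ are admissible.
\end{lemma}

\begin{proof}
Let $E\in\cW$. As $E_1$ is torsion-free, the first map of \eqref{koszul} for $j=0$ is injective. So $E(-S)$ lies in $\cP$ and is generated by its second component $E_0$. Since $K_Y=\pi^*K_X(S)$, Serre duality gives
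\[\Ext^{3+i}(E,E)^*=\Hom\bigl(E(-S),E\otimes\pi^*K_X[-i]\bigr).\]
This vanishes for $i>0$. For $i=0$ it injects into $\Hom(E_0,E_1\otimes K_X)$, which is zero by semistability.

Fix the class of $E$, so that $E_1$ lies in a bounded family. Let $N_1$ be the cokernel of $E_0\to E_1$, a quotient of $E_1|_C$. It has bounded rank, its degree is bounded below, and $[N_1]-[E']$ is fixed. If $E\in\cW_-$, then $\deg E'\leq0$. So $N_1$ and $E'$ have finitely many classes, and both are bounded.

Similarly let $N_2$ be the kernel of $I\otimes E_1\to E_0$, a subsheaf of $\mathcal Tor_1(\cO_C,E_1)$. It has bounded rank, its degree is bounded above, and $[N_2]-[E'']$ is fixed. If $E\in\cW_+$, then $\deg E''\geq0$, so $N_2$ and $E''$ are bounded. Hence $\cW_\pm$ have finite type in each class.

Finally, $\cW$ is open, and each subcategory is defined by the absence of certain subobjects or quotients in $\cC$. For $\cW_\pm$ the relevant ones have finitely many classes in a bounded family, so openness follows from the properness of Quot schemes. Surjectivity of $I\otimes E_1\to E_0$ is open, so $\cT_{-1}$ and its twist $\cT_0$ are open.
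\end{proof}

Each of $\cW_\pm$ has two canonical filtrations with two steps. On $\cW_+$ we take the quotient $E''$, or the positive part of $E'$. On $\cW_-$ we take the non-positive quotient of $E''$, or the subobject $E'$. Each is the unique quotient or subobject in $\cC$ which maximizes, respectively,
\[(\rk,\deg),\qquad(\deg,-\rk),\qquad(-\deg,\rk),\qquad(\rk,\deg)\]
in the lexicographic order. So (M) holds.

The categories $\cC_\pm$ are tame, by Proposition \ref{wall} applied to Harder-Narasimhan filtrations on $C$. Put $\delta_\pm=\delta^{\cC_\pm}$. Proposition \ref{wall} transports tameness between $\cT_{-1}$, $\cW_0$ and $\cT_0$, and gives
\[\delta^{\cT_{-1}}*\delta_+=\delta_+*\delta^{\cW_0},\qquad\delta^{\cW_0}*\delta_-=\delta_-*\delta^{\cT_0}.\]
Taking logarithms, we obtain
\begin{equation}\label{blowup}
\e^{\cT_{-1}}=\Ad(\delta_+)\,\e^{\cW_0},\qquad\e^{\cW_0}=\Ad(\delta_-)\,\e^{\cT_0}.
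\end{equation}
Here $\Ad(\delta_\pm)$ is an ordered product of exponentials of brackets with Joyce's classes of semistable sheaves on $C$. Those classes are universal, and are computed in \cite{Bu}. In a given class, each of the two identities and each of their inverses is a finite sum, since it involves only parts of that class in $\cW_+$ or $\cW_-$.

\subsection{Stabilization}
Put $\Phi_j(G)=\Phi(G)(jS)$. Twisting \eqref{blowup} relates $\cT_{j-1}$ and $\cT_j$ by brackets with classes $[\Phi_j(G)]$. Define an \emph{$l$-expansion} of a class $v$ of positive rank to be a finite expression
\[v=[E]+\sum_{j>l}[\Phi_j(G_j)],\qquad E\in\cT_l,\quad G_j\in\Coh C .\]
An object of $\cT_j$ is an extension of some $\Phi_j(G)$ by an object of $\cT_{j-1}$. So an $l$-expansion refines to an $l'$-expansion for any $l'<l$, with the same $G_j$ for $j>l$.

\begin{lemma}\label{stab}
a) There is $l_0$ such that in every $0$-expansion of $v$ the sheaves $G_j$ with $j>l_0$ are torsion.

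b) If all $l$-expansions of $v$ have only torsion $G_j$, there is $l_1$ such that all of them have $G_j=0$ for $j>l_1$.

c) If all $l$-expansions of $v$ have all $G_j=0$, then in class $v$ and in its parts the objects of $\cT_l$ are exactly the $\pi^*H$-semistable torsion-free sheaves.
\end{lemma}

\begin{proof}
a) By Riemann-Roch, $\pi^*H\cdot\ch_2(E)$ is the mean of $H\ch_2(E_0)$ and $H\ch_2(E_1)$. For $E\in\cT_0$ this is bounded above by Bogomolov's inequality on $X$. On the other hand, $\pi^*H\cdot\ch_2\Phi_j(G)=-(j-\frac12)(H\cdot C)\rk G$.

b) The sheaf $E_{-l}$ is slope semistable, and its $\ch_{\leq2}$ is determined by $v$. So $\chi(E_{-l})$ is bounded above by Lemma \ref{bounds} a). Now use
\[\chi(v(-lS))=\chi(E_{-l})-\sum_{j>l}(j-l-1)\operatorname{length}G_j .\]

c) Let $j>l$. An object of class $v$ lying in exactly one of $\cT_{j-1}$ and $\cT_j$ has a non-zero maximal subobject or quotient of the form $\Phi_j(G)$. This would give a non-trivial $l$-expansion. So an object of class $v$ lies in $\cT_l$ if and only if it lies in $\cT_j$ for all $j\gg0$. As $-S$ is relatively ample, this means that it is a torsion-free $\pi^*H$-semistable sheaf. The same follows for the parts of $v$ by taking direct sums.
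\end{proof}

\begin{proof}[Proof of Proposition \ref{bir}]
\textbf{Step 1.} We show that $\cT_0$ is tame and express $\e_v^{\cT_0}$ through the $\e^X$. For tameness we may assume the statement in smaller rank. Write $v_0,v_1$ for the classes of the two components of $v$.

By \eqref{blowup} and a twist, $\e_v^{\cT_0}$ is expressed through finitely many $\e_{v'}^{\cT_0}$ with $v'_0=v_1$. If $v'_1=v'_0$, all objects of class $v'$ are pullbacks, and $\e_{v'}^{\cT_0}$ is the pullback of $\e^X_{v_1}$. Otherwise $v'_1-v_1$ is the class of a non-zero sheaf on $C$, and we repeat. Each repetition raises $s(v_1)$, or preserves it and raises $d(v_1)$. The process stops by Bogomolov's inequality and Lemma \ref{bounds} a).

\textbf{Step 2.} By Lemma \ref{stab}, $\e^Y_v=\e_v^{\cT_l}$ for $l\gg0$. This is a twist of a class from Step 1.

\textbf{Step 3.} Conversely, the pullback of $\e_u^X$ is $\e_v^{\cT_0}$ with $v=\pi^*u$, and it determines $\e^X_u$. Choose $l_0$ as in Lemma \ref{stab} a). By \eqref{blowup}, $\e_v^{\cT_0}$ is expressed through finitely many $\e_{v'}^{\cT_{l_0}}$ with $v=v'+\sum_{0<j\leq l_0}[\Phi_j(G_j)]$. An $l_0$-expansion of $v'$ gives a $0$-expansion of $v$, so part b) applies to each $v'$. Take $l_1\geq l_0$ which works for all of them, and continue to $\cT_{l_1}$. An $l_1$-expansion of any class $v''$ so obtained gives an $l_0$-expansion of some $v'$, and is therefore trivial. By part c), $\e_{v''}^{\cT_{l_1}}=\e_{v''}^Y$.
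\end{proof}

\section{Positive models}\label{mod}

By the minimal model program, a uniruled $3$-fold is birational to a terminal Mori fiber space $X'\to B$. We prove Theorem \ref{models} according to the dimension of $B$. Definition \ref{positive} makes sense for terminal $3$-folds, and is invariant under scaling $H$.

\subsection{Fano $3$-folds and del Pezzo fibrations}
If $B$ is a point, take $H=-K$. If $B$ is a curve, with fiber class $f$, choose $k>0$ such that $A=-K+kf$ is ample, and take $H=A+2kf$. Then $-KH=A^2+kAf$ and $K^2H=A^3$. In both cases (P1) holds and $K^2H>0$.

By Chen's theorem \cite{Ch}, terminal $3$-fold singularities are resolved by a sequence of weighted blow-ups, each of which is a divisorial contraction to a point of a terminal $3$-fold. Let $g\colon Y\to X'$ be one of them, with exceptional divisor $E$. Then $K_Y=g^*K+aE$ with $a>0$, and $H_\epsilon=g^*H-\epsilon E$ is ample for small $\epsilon>0$. Since $E$ maps to a point, on effective divisors we have
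\[-K_YH_\epsilon=g^*(-KH)+a\epsilon E^2\ \geq\ \epsilon_0\,g^*H^2+a\epsilon E^2=\epsilon_0H_{\epsilon'}^2,\qquad\epsilon'=\sqrt{a\epsilon/\epsilon_0}.\]
So for small $\epsilon$ both (P1) and $K^2H>0$ pass to $(Y,H_\epsilon)$. The resolution is therefore $R$-positive for all $R$.

\subsection{Conic bundles}
Let $\dim B=2$. By Sarkisov \cite{Sa} we may pass to a standard conic bundle $\pi_0\colon Y_0\to B$: both varieties are smooth and projective, $\pi_0$ is flat, and $\rho(Y_0/B)=1$. Horizontal divisors may violate (P1), as they do on $\mathbb P^1\times B$ when $K_B$ is ample. We remove them by twisting $Y_0$. This uses the relation between conic bundles and orders \cite{AM,CI}, which we recall in the form needed.

\textbf{Step 1.} Let $\omega$ be the relative canonical bundle. Since $R\pi_{0*}\omega=\cO_B[-1]$, there is an extension
\[0\to\cO\to\cV_0\to\omega^{-1}\to0\]
which is non-split on every fiber, and $R\pi_{0*}\cV_0^\vee=0$. From the sequence $0\to\cV_0^\vee\to\mathcal End\,\cV_0\to\cV_0\to0$ we see that $\Lambda=R\pi_{0*}\mathcal End\,\cV_0$ is a locally free algebra of rank $4$, and that $R\pi_{0*}\cV_0\simeq\Lambda$ as a left module.

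The map $\pi_0^*\Lambda\to\cV_0$ is surjective, and its Pl\"ucker coordinates span the anticanonical system of each fiber. So it embeds $Y_0$ in the Grassmannian of rank $2$ quotients of $\Lambda$. Over a general point $\Lambda$ is a matrix algebra, and the conic consists of all its left ideals of dimension $2$. Hence local automorphisms of the left module $\Lambda$ preserve $Y_0$.

Any locally free left $\Lambda$-module $P$ of rank $1$ thus defines a subvariety $\pi\colon Y\to B$ of the Grassmannian of $P$, with a rank $2$ quotient $\pi^*P\to\cV$. Zariski locally on $B$ the pair $(Y,\cV)$ is isomorphic to $(Y_0,\cV_0)$. So $Y$ is smooth, projective and birational to $Y_0$, and
\begin{equation}\label{push}
R\pi_*\cO=\cO,\qquad R\pi_*\cV^\vee=0,\qquad R\pi_*\mathcal End\,\cV=\Lambda,\qquad R\pi_*\cV=P .
\end{equation}
Preimages of prime divisors are irreducible, as on $Y_0$. So $N^1(Y)$ is spanned by $\xi=-K_{Y/B}$ and $\pi^*N^1(B)$.

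\textbf{Step 2.} Choose $M$ very ample on $B$ with $\Lambda(M)$ globally generated, and let $n\gg0$. Two general sections $\phi_1,\phi_2$ of $\Lambda(nM)$ generate it as a right module. Indeed, in a fiber the pairs which fail to generate a simple quotient $M_k(\mathbb C)$ have codimension $k+1$. This is $3$ off the discriminant curve, and at least $2$ on it.

So the map of left modules $(\phi_1,\phi_2)\colon\Lambda(-nM)\to\Lambda^{\oplus2}$ is locally split. Its cokernel is locally free of rank $1$, by cancellation over semilocal rings. Let $P$ be this cokernel twisted by $M$. Then $P$ and $\cV$ are globally generated, and
\begin{equation}\label{chP}
\ch P=\ch\Lambda\cdot e^{(n+1)M}(1-n^2M^2).
\end{equation}

\textbf{Step 3.} Write $c_1(\cV)=\xi+\pi^*\zeta$ and $8\eta=4c_2(\cV)-c_1(\cV)^2$. Then $\ch\cV=2e^{c_1(\cV)/2}(1-\eta)$. The relative Todd class has the form $e^{\xi/2}(1-\tau)$ with $\tau\in H^4(Y)$. Applying Grothendieck-Riemann-Roch to the four identities \eqref{push} in turn gives
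\begin{gather*}
\pi_*\tau=\tfrac18\pi_*\xi^2,\quad\xi\tau=\tfrac1{24}\xi^3;\qquad\pi_*\eta=-\pi_*\tau;\\
\ch\Lambda=4+\pi_*\xi^2-4\xi\eta;\qquad\ch P=e^{\zeta/2}\bigl(4+\pi_*\xi^2+\tfrac14\xi^3-2\xi\eta\bigr).
\end{gather*}
So $\pi_*\xi^2=-8\pi_*\eta$ and $\xi\eta$ do not depend on $n$. Comparison with \eqref{chP} gives $\zeta=2(n+1)M$ and $\xi^3=-16n^2M^2+O(1)$. From $4c_2(\cV)=(\xi+\pi^*\zeta)^2+8\eta$ we conclude that
\[c_2(\cV)\cdot\xi=-2n^2M^2+O(n),\qquad\pi_*c_2(\cV)=2(n+1)M .\]

\textbf{Step 4.} Let $S=k\xi+\pi^*D$ be a non-zero pseudo-effective class, so that $k\geq0$. Since $\cV$ is globally generated, $c_2(\cV)\cdot S\geq0$. By Step 3 this says $MD\geq k(nM^2-O(1))$. Hence
\[-K_Y\cdot\pi^*M\cdot S=kM(\pi_*\xi^2-2K_B)+2MD\]
is positive for $k>0$, once $n$ is large. If $k=0$, then $D$ is pseudo-effective and non-zero, and the expression is again positive.

Thus $-K_Y\cdot\pi^*M$ is strictly positive on the closed pseudo-effective cone minus the origin. This is an open condition, so (P1) holds for every ample $H$ close to $\pi^*M$. As $H\to\pi^*M$ we have $H^3\to0$ and $K_YH^2\to-2M^2$. So for any given $R$, (P2) also holds for $H$ close enough. This proves Theorem \ref{models}. \qed

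\subsection{The end of the proof}
Let $(X,H)$ and $v$ be as in Theorem \ref{main}, and let $r=\rk v$. Since $K_X$ is not pseudo-effective, $X$ is uniruled. Theorem \ref{models} gives a smooth $(r+2)$-positive model $(X',H')$. If $(X,H)$ is itself $(r+2)$-positive, we take $(X',H')=(X,H)$.

By weak factorization \cite[Theorem 0.1.1]{AKMW}, $X$ and $X'$ are joined by blow-ups and blow-downs with smooth connected centers, in such a way that every member of the chain has a projective birational morphism to $X$ or to $X'$. We may assume that all centers are curves. Indeed, let $C$ be a smooth curve through a point $p$ of a member $Z$. Then the blow-up of $\operatorname{Bl}_pZ$ along the strict transform of $C$ is also the blow-up of $\operatorname{Bl}_CZ$ along the fiber over $p$.

Every member has an ample class $A$ with $KA^2<0$, obtained by perturbing the pullback of $H$ or $H'$. Propositions \ref{sheaves} a) and \ref{bir} therefore apply at each step. They express Joyce's class of $\mathcal M(v)$ through classes of ranks $1,\ldots,r$ on $(X',H')$. Proposition \ref{onmodel} expresses these through classes of rank $1$ on $X'$. Running the chain backwards in rank $1$ expresses those through classes of rank $1$ on $X$. With Remark \ref{pg}, this proves Theorem \ref{main} a).

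Part b) follows from a) and Propositions \ref{stable} and \ref{inv}. \qed

\appendix

\section{Inverting the bracket with a line bundle}

For Fano $3$-folds and positive rank, the injectivity below is due to Karpov and Moreira \cite[Appendix A]{Ka}. We also need rank $0$ and $H^1(\cO_X)\neq0$, so we give a direct argument. The normalization by a descendant of degree $2$ is taken from \cite{BLM} and \cite[Appendix A]{Ka}.

\begin{proposition}\label{inv}
Let $v$ be the class of a sheaf of dimension at least $2$. Let $l_n$ be $-[\cO(-n)]$ or $[\cO(n)]$, and suppose that $Q(v,l_n)\to-\infty$. For $n\gg0$ and every descendant $D'$ of weight $0$ in class $v$, there is a descendant $D$ of weight $0$ in class $v+l_n$ such that
\begin{equation}\label{inverse}
\langle\phi,D'\rangle=\langle[\phi,\e_{l_n}],D\rangle\qquad\text{for all }\phi\in\mathbb L_v .
\end{equation}
\end{proposition}

\begin{proof}
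Put $a=1-\chi(v,v)$. We may assume that $a\geq0$ and $\deg D'=2a$. Twist both classes so that $l_n=\pm[\cO]$. This changes neither $a$ nor $Q=Q(v,l_n)$, and makes $\ch_3(v)\neq0$ for $n\gg0$.

Up to a non-zero factor, $\e_{l_n}$ is integration over $J=\Pic^0(X)$, with universal Chern character $\pm e^p$ for the Poincar\'e class $p\in H^1(J)\otimes H^1(X)$. So $\Sigma_z$ induces a homomorphism
\[\Psi\colon\mathbb D\to\mathcal R[z],\qquad\mathcal R=(\mathbb D/\mathbb D^{>2a})\otimes H^*(J).\]
For $k>a$ and $\gamma\in H^5(X)$,
\[\Psi(\ch_k(pt))=\pm\frac{z^k}{k!},\qquad\Psi(\ch_{k+1}(\gamma))=\pm\frac{z^k}{k!}\int_Xp\,\gamma .\]
The classes $\int_Xp\,\gamma$ span $H^1(J)$. Hence the image of $\Psi$ contains $z^NH^*(J)[z]$ for $N=(2\dim J+1)(a+1)$, which does not depend on $n$. The ring $\mathcal R[z]$ is generated by this image and $H^*(J)[z]$, so the image contains $z^N\mathcal R[z]$.

For $n\gg0$ we can therefore choose $D$ with $\Psi(D)=z^{-Q-1}D'\otimes[pt]$. The element $D'\otimes[pt]$ has top degree in $\mathcal R$, so only $\theta_0$ contributes to \eqref{bracket}. The residue is a fixed non-zero multiple of $\langle\phi,D'\rangle$, and we rescale $D$.

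It remains to give $D$ weight $0$. The descendant $\eta=\ch_4(1)$ has $\partial\eta=\ch_3(v)\neq0$, both in class $v$ and in class $v+l_n$. So $\mathbb D=\ker\partial\oplus\eta\mathbb D$ in both classes. Also $\Psi(\eta)=\eta\otimes1$, because $\int_X(z+p)^4=0$. Choose the extension $\tilde\phi$ which vanishes on $\eta\mathbb D$. Then replacing $D$ by its component in $\ker\partial$ does not change the residue.
\end{proof}

\begin{thebibliography}{BLMNPS}

\bibitem[AKMW]{AKMW} D. Abramovich, K. Karu, K. Matsuki, J. W{\l}odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. 15 (2002).

\bibitem[AM]{AM} M. Artin, D. Mumford, \emph{Some elementary examples of unirational varieties which are not rational}, Proc. London Math. Soc. 25 (1972).

\bibitem[BLM]{BLM} A. Bojko, W. Lim, M. Moreira, \emph{Virasoro constraints for moduli of sheaves and vertex algebras}, Invent. Math. 236 (2024).

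\bibitem[BLMNPS]{BLMNPS} A. Bayer, M. Lahoz, E. Macr\`i, H. Nuer, A. Perry, P. Stellari, \emph{Stability conditions in families}, arXiv:1902.08184.

\bibitem[BMS]{BMS} A. Bayer, E. Macr\`i, P. Stellari, \emph{The space of stability conditions on abelian threefolds, and on some Calabi-Yau threefolds}, Invent. Math. 206 (2016).

\bibitem[BMT]{BMT} A. Bayer, E. Macr\`i, Y. Toda, \emph{Bridgeland stability conditions on threefolds I: Bogomolov-Gieseker type inequalities}, J. Algebraic Geom. 23 (2014).

\bibitem[Bu]{Bu} C. Bu, \emph{Counting sheaves on curves}, Adv. Math. 434 (2023).

\bibitem[Ch]{Ch} J. A. Chen, \emph{Explicit resolution of three dimensional terminal singularities}, arXiv:1310.6445.

\bibitem[CI]{CI} D. Chan, C. Ingalls, \emph{Conic bundles and Clifford algebras}, Contemp. Math. 562 (2012).

\bibitem[FT]{FT} S. Feyzbakhsh, R. P. Thomas, \emph{Rank $r$ DT theory from rank $0$}, Duke Math. J. 173 (2024).

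\bibitem[FT0]{FT0} S. Feyzbakhsh, R. P. Thomas, \emph{Curve counting and S-duality}, \'Epijournal G\'eom. Alg\'ebrique 7 (2023).

\bibitem[FT1]{FT1} S. Feyzbakhsh, R. P. Thomas, \emph{Rank $r$ DT theory from rank $1$}, arXiv:2108.02828.

\bibitem[GRT]{GRT} D. Greb, J. Ross, M. Toma, \emph{Variation of Gieseker moduli spaces via quiver GIT}, Geom. Topol. 20 (2016).

\bibitem[HL1]{HL1} D. Halpern-Leistner, \emph{Remarks on $\Theta$-stratifications and derived categories}, arXiv:1502.03083.

\bibitem[HL2]{HL2} D. Halpern-Leistner, \emph{A categorical perspective on non-abelian localization}, arXiv:2509.24009.

\bibitem[Jo]{Jo} D. Joyce, \emph{Configurations in abelian categories IV. Invariants and changing stability conditions}, Adv. Math. 217 (2008).

\bibitem[Joy]{Joy} D. Joyce, \emph{Enumerative invariants and wall-crossing formulae in abelian categories}, arXiv:2111.04694.

\bibitem[Ka]{Ka} I. Karpov, \emph{On the Feyzbakhsh-Thomas programme for Fano $3$-folds}, with an appendix joint with M. Moreira, arXiv:2607.13982.

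\bibitem[KL]{KL} Y.-H. Kiem, J. Li, \emph{Localizing virtual cycles by cosections}, J. Amer. Math. Soc. 26 (2013).

\bibitem[KM]{KM} I. Karpov, M. Moreira, \emph{Generalized $K$-theoretic invariants and wall-crossing via non-abelian localization}, arXiv:2512.22360.

\bibitem[Ko]{Ko} N. Koseki, \emph{Perverse coherent sheaves on blow-ups at codimension $2$ loci}, arXiv:1710.01915.

\bibitem[La]{La} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).

\bibitem[LLPZ]{LLPZ} C. Li, Z. Liu, A. Perry, X. Zhao, \emph{Generalized Bogomolov-Gieseker inequalities via Frobenius}, arXiv:2610.18595.

\bibitem[Mo]{Mo} S. Mozgovoy, \emph{Wall-crossing structures on surfaces}, preprint, 2022.

\bibitem[NY]{NY} H. Nakajima, K. Yoshioka, \emph{Perverse coherent sheaves on blow-up. II, III}, arXiv:0806.0463, arXiv:0911.1773.

\bibitem[PT]{PT} D. Piyaratne, Y. Toda, \emph{Moduli of Bridgeland semistable objects on $3$-folds and Donaldson-Thomas invariants}, arXiv:1504.01177.

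\bibitem[Re]{Re} N. Rekuski, \emph{An asymptotic $\Gamma$-BMT inequality}, arXiv:2610.31399.

\bibitem[Sa]{Sa} V. G. Sarkisov, \emph{On conic bundle structures}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).

\bibitem[To]{To} Y. Toda, \emph{Bogomolov-Gieseker-type inequality and counting invariants}, J. Topol. 6 (2013).

\bibitem[VdB]{VdB} M. Van den Bergh, \emph{Three-dimensional flops and noncommutative rings}, Duke Math. J. 122 (2004).

\end{thebibliography}

\end{document}
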